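\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bfx{{\mathbf x}}\def\bfy{{\mathbf y}}\def\bfz{{\mathbf z}}
\def\bflam{{\boldsymbol\lambda}}
\def\calA{{\mathcal A}}\def\calS{{\mathcal S}}\def\calW{{\mathcal W}}
\def\calX{{\mathcal X}}\def\calZ{{\mathcal Z}}
\def\dbC{{\mathbb C}}\def\dbF{{\mathbb F}}\def\dbP{{\mathbb P}}
\def\dbQ{{\mathbb Q}}\def\dbZ{{\mathbb Z}}
\def\alp{{\alpha}}\def\bet{{\beta}}\def\del{{\delta}}\def\tet{{\theta}}
\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}

\begin{document}
\title[Sharp paucity estimates]{Sharp paucity estimates for triples of diagonal equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Br\"udern and Wooley showed that certain systems of three diagonal equations in ten
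variables, of degrees $k$, $m$ and $n$, have $12B^5+O(B^{5-\del})$ positive solutions of
height at most $B$, for any $\del<1/12$. We reach the essentially optimal range $\del<1$
whenever $kn\ge 8$, with $49$ exceptions, and the range $\del<1/4$ in every case. The main
tool is an extension of Salberger's estimate for rational points on surfaces to varieties
of any dimension.
\end{abstract}
\maketitle

\section{Introduction}
Our subject is the system of equations
\begin{equation}\label{1.1}
\sum_{i=1}^5 (x_i^k-y_i^k)=\sum_{i=1}^3 (x_i^n-y_i^n)=\sum_{i=4}^5 (x_i^m-y_i^m)=0,
\end{equation}
in which $k$, $m$ and $n$ are natural numbers. Let $N_{k,m,n}(B)$ count its solutions in
integers with $1\le x_i,y_i\le B$. The variables with $i\le 3$ form the \emph{leading
block}, and the others the \emph{trailing block}. A solution is \emph{diagonal} if in each
block the $y_i$ are a permutation of the $x_i$, and the number of diagonal solutions is
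$T(B)=12B^5+O(B^4)$. We call $(k,m,n)$ \emph{admissible} when
\[
k\notin\{m,n\},\qquad \{k,n\}\ne\{1,2\}\qquad\text{and}\qquad (k,m,n)\ne(3,1,1).
\]
Br\"udern and Wooley \cite{BW2021} proved that for admissible triples one has
\begin{equation}\label{1.2}
N_{k,m,n}(B)=12B^5+O(B^{5-\del})
\end{equation}
whenever $\del<1/12$, and that paucity fails for the other triples with $k\notin\{m,n\}$.
Their proof allows any $\del<1/3$ if $m\ge 3$ or $n\ge 2$. Since $N_{k,m,n}(B)$ jumps by
$\gg B^4$ as $B$ passes through an integer, no exponent $\del>1$ is possible. We come
arbitrarily close to this limit for all but finitely many triples with $kn\ge 8$.

\begin{theorem}\label{theorem1.1}
Let $(k,m,n)$ be an admissible triple with $kn\ge 8$, other than
\[
(2,1,n)\ \ (4\le n\le 7),\qquad (k,2,1)\ \ (8\le k\le 15),\qquad
(k,1,1)\ \ (8\le k\le 44).
\]
Then, for each $\eps>0$, one has
\[
N_{k,m,n}(B)=12B^5+O(B^{4+\eps}).
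\]
The same conclusion holds when $kn=3$ and $m\ge 9$.
\end{theorem}

For the triples that remain we have the following estimate.

\begin{theorem}\label{theorem1.2}
For every admissible triple, the formula \eqref{1.2} holds whenever $\del<1/4$. If
$(m,n)\ne(1,1)$, it holds whenever $\del<1/3$. If in addition $\{k,n\}\ne\{1,4\}$, it
holds whenever $\del<1/2$.
\end{theorem}

One expects the conclusion of Theorem \ref{theorem1.1} for every admissible triple, and
this we do not prove. To explain one obstacle, write $S_n(B)$ for the number of solutions
of
\[
x_1^n+x_2^n+x_3^n=y_1^n+y_2^n+y_3^n
\]
with $1\le x_i,y_i\le B$. We show in \S2 that if \eqref{1.2} holds for the triple
$(1,2,3)$ with some $\del\le 1$, then
\begin{equation}\label{1.3}
S_3(B)\ll B^{4-\del}.
\end{equation}
Any exponent $\del>1/2$ for this triple would therefore save a power of $B$ in Hua's bound
$S_3(B)\ll B^{7/2+\eps}$, and the full range $\del<1$ would give the conjectured bound
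$S_3(B)\ll B^{3+\eps}$.

Theorem \ref{theorem1.1} rests on a general estimate. By a \emph{variety} we mean an
irreducible closed subvariety of projective space over $\overline{\dbQ}$. The height of a
rational point is the largest modulus of its coprime integral coordinates.

\begin{theorem}\label{theorem1.3}
Let $X\subseteq\dbP^M$ be a variety of dimension $r\ge 1$ and degree $d$, and let $\calS$
be a set of rational points of $X$ of height at most $B$. Let
$\tet_1\ge\dots\ge\tet_r>0$. Suppose that for $1\le j\le r$, every $j$-dimensional variety
$Y\subseteq X$ that meets $\calS$ satisfies
\begin{equation}\label{1.4}
(1+1/j)(\deg Y)^{-1/j}\le\tet_j.
\end{equation}
Then
\[
{\rm card}(\calS)\ll_{M,d,\eps}B^{\tet_1+\dots+\tet_r+\eps}.
\]
If all points of $\calS$ have the shape $(1:z_1:\dots:z_M)$ with $z_i\in\dbZ$, then the
factor $1+1/j$ may be omitted from \eqref{1.4}.
\end{theorem}

We refer to the last assertion as the \emph{affine case}. The theorem belongs to the
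determinant method of Bombieri and Pila \cite{BP1989} and Heath-Brown \cite{HB2002}.
Applying that method one dimension at a time, as Salberger and Wooley \cite{SW2010} do,
leads to the exponent $\tet_1+2\tet_2+\dots+r\tet_r$. For $r=2$, the exponent
$\tet_1+\tet_2$ comes from Salberger's global method \cite{Sal2023}, and we take from him
the idea of following a point through congruence classes to a growing product of primes.
Verzobio \cite{Ver2025} applies the global method to threefolds, and Lutsko, Rome and
Technau \cite{LRT2026} combine the iteration of \cite{SW2010} with Salberger's bound for
surfaces. Our new step is to choose the primes at random. A symmetry argument then shows
that the subvariety attached to a congruence class has good reduction at nearly all of the
primes defining that class. The same primes may therefore be used again in each lower
dimension.

Two of the consequences that we need are of interest in their own right. Write
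$E_{k,n}(B)$ for the number of solutions of
\begin{equation}\label{1.5}
\sum_{i=1}^3(x_i^k-y_i^k)=\sum_{i=1}^3(x_i^n-y_i^n)=0
\end{equation}
with $1\le x_i,y_i\le B$ in which $\bfy$ is not a permutation of $\bfx$.

\begin{theorem}\label{theorem1.4}
{\rm (a)} If $k\ne n$ and $k+n\ge 6$, then
\[
E_{k,n}(B)\ll B^{2+\eps}+B^{4(kn)^{-1/3}+\eps}.
\]
In particular, one has $E_{k,n}(B)\ll B^{2+\eps}$ when $k\ne n$ and $kn\ge 8$.

{\rm (b)} If $n\ge 8$, then $S_n(B)\ll B^{3+\eps}$.
\end{theorem}

For comparison, Salberger \cite{Sal2007} has $E_{k,n}(B)\ll B^{5/2+\eps}$ for $kn\ge 8$.
The asymptotic formula $S_n(B)\sim 6B^3$ was proved by Browning and Heath-Brown
\cite{BHB2004} for $n\ge 33$, and by Salberger \cite{Sal2005} for $n>25$.

In \S2 we recall the decomposition of $N_{k,m,n}(B)$ used in \cite{BW2021}, and sharpen one
of its divisor estimates. Theorem \ref{theorem1.3} is proved in \S3. The geometry required
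to apply it is collected in \S4, and in \S5 we obtain Theorem \ref{theorem1.4} together
with an inhomogeneous companion. The triples $(k,1,1)$ with $k\ge 45$ are treated in \S6.
In \S7 we refine the complification argument of \cite{BW2019,BW2021} to deal with smaller
$k$, and in \S8 we assemble the proofs of Theorems \ref{theorem1.1} and \ref{theorem1.2}.

Throughout, $B$ is large. Except in \S3, statements involving $\eps$ are asserted for every
$\eps>0$, and implicit constants depend at most on $\eps$, $k$, $m$ and $n$. A conic is
always irreducible.

\section{Infrastructure and a divisor estimate}
Fix an admissible triple. Following \cite{BW2021}, let $u(h)=u_{k,n}(h)$ be the number of
solutions of
\[
\sum_{i=1}^3(x_i^k-y_i^k)=h,\qquad \sum_{i=1}^3(x_i^n-y_i^n)=0,
\]
and let $v(h)=v_{k,m}(h)$ be the number of solutions of
\[
x_1^k+x_2^k-y_1^k-y_2^k=h,\qquad x_1^m+x_2^m=y_1^m+y_2^m,
\]
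the variables being integers in $[1,B]$. By strict convexity, $v(0)$ counts only diagonal
solutions. Hence
\begin{equation}\label{2.1}
N_{k,m,n}(B)-T(B)=v(0)E_{k,n}(B)+\Xi,\qquad\text{where}\quad \Xi=\sum_{h\ne 0}u(h)v(h),
\end{equation}
and $v(0)\le 2B^2$. Likewise, the sum $w_m(B)=\sum_{h\ne 0}v(h)$ is the number of
non-diagonal solutions of $x_1^m+x_2^m=y_1^m+y_2^m$.

We quote some known estimates. The work of Vaughan and Wooley \cite{VW1995}, Wooley
\cite{Woo1996} and Salberger \cite{Sal2007} gives
\begin{equation}\label{2.2}
E_{3,1}(B)\ll B^{2+\eps},\qquad E_{3,2}(B)\ll B^{7/3+\eps},\qquad E_{k,n}(B)\ll B^{8/3},
\end{equation}
the last whenever $k\ne n$ and $\max\{k,n\}\ge 3$ (see \cite[(2.11)]{BW2021}). By
orthogonality, therefore,
\begin{equation}\label{2.3}
u(h)\le u(0)\ll B^3.
\end{equation}
Hua's lemma \cite[Lemma 2.5]{Vau1997} supplies the bounds
\begin{equation}\label{2.4}
w_2(B)\ll B^{2+\eps},\qquad S_2(B)\ll B^{4+\eps},\qquad S_n(B)\ll B^{7/2+\eps}\quad(n\ge 3).
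\end{equation}
Finally, from Heath-Brown \cite{HB1997} and Hooley \cite{Hoo1981}, one has
\begin{equation}\label{2.5}
w_3(B)\ll B^{4/3+\eps},\qquad w_m(B)\ll B^{5/3+\eps}\quad (m\ge 3).
\end{equation}

\begin{lemma}\label{lemma2.1}
Suppose that $h\ne 0$ and $m\in\{1,2\}$. Then $v_{k,m}(h)\ll B^\eps$ when $k\ge 3$, and
$v_{k,m}(h)\ll B^{1+\eps}$ when $\{k,m\}=\{1,2\}$.
\end{lemma}

\begin{proof}
We may suppose that $|h|\le 2B^k$. Everything is contained in \cite[Lemma 4.1]{BW2021}
except for the case $m=2$, $k\ge 3$, in which the bound given there is $B^{1+\eps}$. In
this case a solution satisfies $(x_1-y_1)(x_1+y_1)=(y_2-x_2)(y_2+x_2)\ne 0$. There are
therefore non-zero integers $a,b,c,d$, of modulus at most $2B$, with
\[
x_1-y_1=ac,\quad y_2-x_2=ad,\quad x_1+y_1=bd,\quad y_2+x_2=bc,
\]
and then
\begin{equation}\label{2.6}
2^kh=(bd+ac)^k-(bd-ac)^k+(bc-ad)^k-(bc+ad)^k.
\end{equation}
The polynomial on the right is divisible by $a$ and by $t=c-d$, so there are $O(B^\eps)$
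choices for $a$ and $t$, and $t\ne 0$. Reducing \eqref{2.6} modulo $d$, we find that $d$
divides
\[
2^kh-(1-(-1)^k)(at)^k.
\]
This integer is plainly non-zero when $k$ is even. It is also non-zero when $k$ is odd,
since $at=x_1+x_2-y_1-y_2$ and $h$ have opposite signs. Indeed, with $x_1^2+x_2^2$ held
fixed, $x_1+x_2$ is a strictly decreasing function of $|x_1^2-x_2^2|$, while $x_1^k+x_2^k$
is strictly increasing. There are thus $O(B^\eps)$ choices for $a$, $c$ and $d$. As a
polynomial in $b$, the right hand side of \eqref{2.6} has leading term
$2kacd(d^{k-2}-c^{k-2})b^{k-1}$. Its coefficient is non-zero because $c$ and $d$ are
distinct and of the same sign, and so $O(1)$ choices for $b$ remain.
\end{proof}

Since $w_1(B)\le B^3$, it follows from this lemma and \eqref{2.4} that for $k\ge 3$ one has
\begin{equation}\label{2.7}
\sum_{h\ne 0}v_{k,1}(h)^2\ll B^{3+\eps}\qquad\text{and}\qquad
\sum_{h\ne 0}v_{k,2}(h)^2\ll B^{2+\eps}.
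\end{equation}

We close this section by justifying \eqref{1.3}. Take $(k,m,n)=(1,2,3)$. When $h$ is even
and $|h|\le B/5$, the solutions
\[
(x_1,x_2,y_1,y_2)=(t+h,\,2t-h/2,\,t-h,\,2t+h/2)\qquad (B/5<t\le 2B/5)
\]
show that $v(h)\gg B$. For each solution counted by $S_3(B/15)$, the integer
$\sum(x_i-y_i)$ is even and of modulus at most $B/5$. Hence
$S_3(B/15)\ll u(0)+B^{-1}\Xi$, and \eqref{1.3} follows from \eqref{1.2}, \eqref{2.1} and
\eqref{2.3}.

\section{The determinant method with random primes}
In this section we prove Theorem \ref{theorem1.3}. We fix $\eps$ with $0<\eps<1/10$, and
identify rational points with primitive integral vectors. For a variety $Y$ of dimension
$j\ge 1$, write $\vartheta(Y)$ for the left hand side of \eqref{1.4}, without the factor
$1+1/j$ in the affine case. In that case, all rational points considered have first
coordinate $1$.

Let $x$ be a rational point of $Y$. A prime $p$ is \emph{good} for $(Y,x)$ if there are
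$M-j$ integral forms vanishing on $Y$ whose gradients at $x$ are linearly independent
modulo $p$. Otherwise $p$ is \emph{bad}. When $Y$ is a point, we regard every prime as
good. A subset of $Y$ is \emph{$D$-dense} if every form of degree $D$ that vanishes on it
vanishes on $Y$. The second part of our first lemma is the local determinant estimate of
\cite{HB2002} and \cite{Sal2023}, in the form that we need.

\begin{lemma}\label{lemma3.1}
For each $e\ge 1$ there is an integer $D=D(e)\ge e$, depending only on $M$, $e$ and $\eps$,
with the following property. Let $Y\subseteq\dbP^M$ be a variety of dimension $j\ge 1$ and
degree $e$. Let $\calA\subset Y$ be a $D$-dense set of rational points of height at most
$B$, and let $x\in\calA$.
\begin{enumerate}
\item[(i)] If $x$ is a non-singular point of $Y$, then the product of the primes that are
bad for $(Y,x)$ is at most $B^{O(1)}$.
\item[(ii)] Let $q$ be a product of distinct primes good for $(Y,x)$. If, for each $p\mid q$,
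all points of $\calA$ have the same image in $\dbP^M(\dbF_p)$, then
$q\ll B^{\vartheta(Y)+\eps}$.
\end{enumerate}
The implicit constants depend only on $M$, $e$ and $\eps$.
\end{lemma}

\begin{proof}
By density, the forms of degree $D$ vanishing on $Y$ make up the kernel of an integral
matrix with $O(1)$ columns and with entries at most $B^D$ in modulus. This kernel has a
basis of integral forms with coefficients of size $B^{O(1)}$. If $x$ is non-singular, the
gradients of these forms at $x$ span a space of dimension $M-j$. This is clear if
$j\ge M-1$. Otherwise, the cones over $Y$ with general vertex of dimension $M-j-2$ are
hypersurfaces of degree $e\le D$, non-singular at $x$, whose tangent hyperplanes at $x$
intersect in the tangent space of $Y$ (compare \cite{Mum1970}). Some minor of order $M-j$
of the matrix of gradients is thus a non-zero integer of size $B^{O(1)}$. Every bad prime
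divides it, and (i) follows.

In proving (ii), we take the constants in $O$-terms to be independent of $D$. Let $H(i)$ be
the Hilbert function of a hypersurface of degree $e$ in $\dbP^{j+1}$, and put
\[
s=H(D)=eD^j/j!+O(D^{j-1}).
\]
A general projection maps $Y$ onto such a hypersurface, so the Hilbert function of $Y$ is
at least $H$. We may therefore choose monomials $F_1,\dots,F_s$ of degree $D$ that are
linearly independent on $Y$. By density, there are points $x^{(1)},\dots,x^{(s)}\in\calA$
for which $\Delta=\det(F_a(x^{(b)}))$ is non-zero, and plainly $|\Delta|\le s!\,B^{Ds}$. In
the affine case we choose the monomials successively, so that for each $i\le D$ at least
$H(i)$ of them have degree at most $i$ in $z_1,\dots,z_M$. The exponent $Ds$ may then be
replaced by
\[
\sum_{0\le i<D}(s-H(i))=\frac{j}{j+1}Ds+O(s).
\]

Let $p\mid q$, and dehomogenise with respect to a coordinate of $x$ not divisible by $p$.
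By Euler's identity, the gradients of the $M-j$ forms in the definition of a good prime
remain independent modulo $p$. By the implicit function theorem over $\dbZ_p$, the affine
coordinates of the points of $\calA$ are the values of fixed power series over $\dbZ_p$ in
$j$ parameters lying in $p\dbZ_p$. Expand $\Delta$ multilinearly. Only terms involving $s$
distinct monomials in these parameters survive. Hence $p^A\mid\Delta$, where $A$ is the
least possible sum of the degrees of $s$ distinct monomials in $j$ variables. One has
\[
A=\frac{j}{j+1}(j!\,s)^{1/j}s+O(s)=\frac{j}{j+1}e^{1/j}Ds+O(s).
\]
Since $q^A\le|\Delta|$, we obtain $q\le (s!)^{1/A}B^{\vartheta(Y)+O(1/D)}$, and (ii)
follows on taking $D$ large.
\end{proof}

For the rest of this section, implicit constants depend only on $M$, $d$ and $\eps$. We
attach a subvariety to each point of a finite set, in a way that rarely changes as the set
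shrinks.

\begin{lemma}\label{lemma3.2}
To each $\calA\subseteq\calS$ and each $x\in\calA$ one can assign a variety $Y(\calA,x)$ of
degree $O(1)$, with $x\in Y(\calA,x)\subseteq X$, so that the following hold.
\begin{enumerate}
\item[(a)] The variety $Y=Y(\calA,x)$ is non-singular at $x$, and $\calA\cap Y$ is
$D(\deg Y)$-dense in $Y$.
\item[(b)] For fixed $\calA$, only $O(1)$ varieties occur as $x$ runs over $\calA$.
\item[(c)] There is a number $C=C(M,d,\eps)$ such that, for any chain
$\calA_0\supseteq\calA_1\supseteq\cdots$ of subsets of $\calS$ containing $x$, one has
$Y(\calA_t,x)\ne Y(\calA_{t-1},x)$ for at most $C$ values of $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an enumeration of the countably many subvarieties of $X$, and put $Y_0=X$. Given $Y_i$,
let $I_i$ be the space of forms of degree $D(\deg Y_i)$ vanishing on $\calA\cap Y_i$. If
$x$ is a singular point of $Y_i$, let $W_i$ be the singular locus of $Y_i$. Otherwise, let
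$W_i$ be the set of common zeros of $I_i$ on $Y_i$. Take $Y_{i+1}$ to be the first
irreducible component of $W_i$ containing $x$, and define $Y(\calA,x)=Y_r$.

If $Y_{i+1}=Y_i$, then $Y_i$ has property (a) and the sequence is constant thereafter. If
this does not happen for any $i<r$, then $Y_r=\{x\}$ and (a) is trivial. Inductively, $W_i$
is cut out in $Y_i$ by forms of bounded degree, so by B\'ezout's theorem its components are
bounded in number and in degree. For fixed $\calA$ and $Y_i$ there are at most two
possibilities for $W_i$. This proves (b) and the bound for the degree.

For (c), observe that $Y_{i+1}$ is determined by $x$, $Y_i$ and $I_i$. On an interval of
values of $t$ on which $Y_i$ is constant, the space $I_i$ increases with $t$ and has
bounded dimension. Thus $Y_{i+1}$ changes $O(1)$ times on this interval, and (c) follows
by induction on $i$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.3}]
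Since $\vartheta(Y)\le 2$ for every $Y$, we may suppose that $\tet_1\le 2$. Put
\[
L=\lceil(2C+2)/\eps\rceil,\qquad \eta=\eps/L,\qquad P=B^\eta,\qquad K=\lceil 3/\eta\rceil.
\]
Choose a sequence $p_1,\dots,p_K$ of distinct primes in $(P,2P]$ uniformly at random. For
$x\in\calS$ and $0\le t\le K$, let $\calA_t(x)$ be the set of points of $\calS$ having the
same image as $x$ in $\dbP^M(\dbF_{p_i})$ for all $i\le t$. We call these sets the
\emph{classes of level $t$}. Write $Y^{(t)}(x)=Y(\calA_t(x),x)$, and let $b_t(x)$ be the
number of primes among $p_1,\dots,p_t$ that are bad for $(Y^{(t)}(x),x)$.

Fix $x$, and let $t\ge 1$. The variety $Y^{(t)}(x)$ is unchanged when $p_1,\dots,p_t$ are
permuted. The expectation of $b_t(x)/t$ is therefore equal to the probability that $p_t$ is
bad for $(Y^{(t)}(x),x)$, and this is at most
\[
{\rm Prob}\bigl(Y^{(t)}(x)\ne Y^{(t-1)}(x)\bigr)+
{\rm Prob}\bigl(p_t\text{ is bad for }(Y^{(t-1)}(x),x)\bigr).
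\]
By Lemma \ref{lemma3.2}(c), the sum over $t$ of the first probability is at most $C$. The
variety $Y^{(t-1)}(x)$ is determined by $p_1,\dots,p_{t-1}$, and by Lemmata
\ref{lemma3.2}(a) and \ref{lemma3.1}(i), only $O(1)$ primes exceeding $P$ are bad for it at
$x$. The second probability is thus $O(P^{-1}\log P)$. For large $B$, it follows that
$\sum_t b_t(x)/t$ has expectation at most $C+1$, and so
\begin{equation}\label{3.1}
\sum_{t=1}^K b_t(x)/t\le 2C+2
\end{equation}
with probability at least $1/2$. Hence we may fix the primes in such a way that
\eqref{3.1} holds for at least half of the points $x\in\calS$. It suffices to count these.

Given such a point, and $1\le j\le r$, let $t_j$ be the least integer
$t\ge(\tet_j+5\eps)/\eta$ with $b_t(x)\le\eps t$. By \eqref{3.1}, the latter inequality
cannot fail for $L$ consecutive values of $t$. Thus $t_j$ exists, and
\[
t_1\ge\dots\ge t_r,\qquad \eta t_j\le\tet_j+6\eps .
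\]
We claim that
\begin{equation}\label{3.2}
\dim Y^{(t_j)}(x)<j\qquad(1\le j\le r).
\end{equation}
Suppose that $Y=Y^{(t_j)}(x)$ has dimension $i\ge j$, so that
$\vartheta(Y)\le\tet_i\le\tet_j$. Let $q$ be the product of those primes among
$p_1,\dots,p_{t_j}$ that are good for $(Y,x)$. Then
\[
q\ge P^{(1-\eps)t_j}\ge B^{(1-\eps)(\tet_j+5\eps)}\ge B^{\tet_j+2\eps}.
\]
But Lemma \ref{lemma3.1}(ii), applied to $\calA_{t_j}(x)\cap Y$, gives
$q\ll B^{\tet_j+\eps}$. This contradiction proves \eqref{3.2}.

There are $O(1)$ possibilities for $(t_1,\dots,t_r)$. Fix one, consider only the points
giving rise to it, and put $t_{r+1}=0$. Within a class of level $t_{j+1}$, these points lie
on $O(1)$ varieties of bounded degree and of dimension at most $j$. For $j=r$ this is
trivial, and for $j<r$ it follows from \eqref{3.2} and Lemma \ref{lemma3.2}(b). The
reduction of such a variety at a prime above $p$ has dimension at most $j$ and bounded
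degree, and so contains $O(p^j)$ points of $\dbP^M(\dbF_p)$. Our points in a class of level
$t_{j+1}$ therefore occupy $O(P^{j(t_j-t_{j+1})})$ classes of level $t_j$. Finally, by
\eqref{3.2} with $j=1$, a class of level $t_1$ contains $O(1)$ of our points. Their number
is consequently
\[
\ll\prod_{j=1}^rP^{j(t_j-t_{j+1})}=P^{t_1+\dots+t_r}\le B^{\tet_1+\dots+\tet_r+6r\eps}.
\]
Since $\eps$ may be taken arbitrarily small, the theorem follows.
\end{proof}

\section{Subvarieties of small degree}
To apply Theorem \ref{theorem1.3} we must locate the subvarieties of small degree. We say
that a collection of subvarieties \emph{covers} $X$ if its union is Zariski dense in $X$.
When the degrees are bounded, the theory of Chow varieties shows that some irreducible
algebraic family then covers $X$. The first two lemmata are standard, and we include brief
proofs.

\begin{lemma}\label{lemma4.1}
A variety of dimension $j$ and degree at most $j$ contains a line through each of its
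points. A surface of degree $3$ contains a line or a conic through each of its points.
\end{lemma}

\begin{proof}
By specialisation, it suffices to consider a general point. A general projection is a
finite birational map onto a hypersurface of the same degree $e$ in $\dbP^{j+1}$, and a
curve through a general point of the image lifts to a curve of the same degree. The lines
on the hypersurface through a given point are defined by $e$ equations in $\dbP^j$, and
these are soluble if $e\le j$. A cubic surface in $\dbP^3$ contains a line, and the planes
through this line cut out residual curves of degree at most $2$.
\end{proof}

\begin{lemma}\label{lemma4.2}
Let the variety $X\subset\dbP^M$ be a complete intersection of hypersurfaces of degrees
$d_1,\dots,d_c$, and put $\kappa=d_1+\dots+d_c-M-1$. Let $1\le j<\dim X$, and suppose that
the singular locus of $X$ is empty or has dimension at most $j-2$. If $X$ is covered by
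$j$-dimensional varieties of degree $e$, then the section of $X$ by $j-1$ general
hyperplanes contains an irreducible curve of degree $e$ whose geometric genus $g$ satisfies
\[
2g-2\ge(\kappa+j-1)e.
\]
In particular, one has $e\ge\kappa+j+2$.
\end{lemma}

\begin{proof}
By Bertini's theorems, the section $X'$ is non-singular and is covered by irreducible
curves of degree $e$. Its canonical class is $\kappa+j-1$ times the hyperplane class. By
passing to a subfamily and normalising, we obtain a smooth family of curves whose total
space has the same dimension as $X'$ and dominates $X'$. The ramification divisor of this
map is effective, and its degree on a general member of the family is
$2g-2-(\kappa+j-1)e$. This degree is therefore non-negative. The last assertion follows
from the bound $2g-2\le e(e-3)$.
\end{proof}

Write $(z_1,\dots,z_6)=(x_1,x_2,x_3,y_1,y_2,y_3)$. Let $\calX\subset\dbP^5$ be defined by
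\eqref{1.5}, and for $h\ne 0$ let $\calZ_h\subset\dbP^6$ be defined by
\[
\sum_{i=1}^3(x_i^k-y_i^k)=hz_0^k,\qquad \sum_{i=1}^3(x_i^n-y_i^n)=0.
\]
These varieties are in general singular, so curves on them need a separate argument.

\begin{lemma}\label{lemma4.3}
Suppose that $k\ne n$ and $k+n\ge 6$. Then $\calX$ and $\calZ_h$ are irreducible complete
intersections of degree $kn$ with finitely many singular points. The threefold $\calX$ is
not covered by lines and conics, and the fourfold $\calZ_h$ is not covered by lines. Every
threefold in $\calZ_h$ has degree divisible by $kn$.
\end{lemma}

\begin{proof}
Put $a=\max\{k,n\}$ and $b=\min\{k,n\}$. Up to non-zero constant factors, the $2\times 2$
minors of the Jacobian matrix of $\calX$ are
\[
J_{il}=(z_iz_l)^{b-1}(z_i^{a-b}-z_l^{a-b})\qquad(1\le i,l\le 6,\ i\ne l),
\]
and these have finitely many common zeros in $\dbP^5$. For $\calZ_h$ one has in addition
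the minors $z_0^{k-1}z_i^{n-1}$. Since $z_1,\dots,z_6$ have no common zero on $\calZ_h$,
any singular point of $\calZ_h$ has $z_0=0$ and is singular on $\calX$. A complete
intersection of dimension at least $2$ with isolated singularities is normal and connected,
and the first assertion follows. A general hyperplane section of $\calZ_h$ is a
non-singular complete intersection of dimension $3$. By the Lefschetz theorem its Picard
group is generated by the hyperplane class, which gives the last assertion.

Let $X$ be either variety, of dimension $r$, and suppose that $X$ is covered by curves of
degree $e$, where $(r,e)$ is $(3,1)$, $(3,2)$ or $(4,1)$. Then there is a vector
$\bfz(t,\bflam)$ of polynomials of degree at most $e$ in $t$, holomorphic in $\bflam$ on a
polydisc in $\dbC^{r-1}$, such that each map $t\mapsto\bfz(t,\bflam)$ embeds $\dbP^1$ in
$X$ as a curve of degree $e$, and such that the $(r+1)\times(r+3)$ matrix $Q$ with rows
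\[
\bfz,\quad \partial\bfz/\partial t,\quad \partial\bfz/\partial\lambda_1,\ \dots,\
\partial\bfz/\partial\lambda_{r-1}
\]
has rank $r+1$ in general. After passing to a smaller polydisc and changing the parameter
$t$, we may suppose that the curves meet the singular locus precisely at distinct finite
values $t_1(\bflam),\dots,t_\nu(\bflam)$, holomorphic in $\bflam$. The corresponding points
of $X$ do not depend on $\bflam$. Hence $\nu\le e$, since otherwise all of the curves would
lie in a fixed line or plane.

Fix a general $\bflam$. For general $t$, the rows of $Q$ span the kernel of the Jacobian
matrix. There is therefore a non-zero rational function $\phi(t)$ such that each maximal
minor of $Q$ is $\pm\phi(t)$ times the complementary minor of the Jacobian matrix. On
replacing the first row of $Q$ by $\bfz-e^{-1}t\,\partial\bfz/\partial t$, we see that the
maximal minors of $Q$ have degree at most $(r+1)e-2$. Since $t=\infty$ gives a non-singular
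point, some Jacobian minor has degree exactly $(k+n-2)e$. Thus $\phi$ vanishes at infinity
to order at least $2+(k+n-r-3)e$, a positive number in each of our three cases.

The poles of $\phi$ lie among the $t_\mu$. The point $\bfz(t_\mu(\bflam),\bflam)$ is
projectively constant, and differentiation shows that $Q$ has rank at most $2$ at
$t=t_\mu$. Its maximal minors therefore vanish there to order at least $r-1$. Choose
$i\ge 1$ with $z_i(t_\mu)\ne 0$. Then some ratio $z_l/z_i$ with $l\ge 1$ has non-zero
derivative at $t_\mu$. On $\calX$ this holds because the curve is embedded, and on
$\calZ_h$ it holds because $z_0$ cannot be the only coordinate to vary along a line. If
$z_l(t_\mu)\ne 0$, then $J_{il}$ has a simple zero at $t_\mu$, and otherwise it has a zero
of order $b-1$. Hence $\phi$ has a pole of order at most $\max\{0,b-r\}$ at $t_\mu$.
Comparing zeros and poles, we obtain
\[
0<2+(k+n-r-3)e\le e\max\{0,b-r\}.
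\]
This forces $b>r$ and $2+(a-3)e\le 0$, which is impossible since $a\ge 4$.
\end{proof}

When $k$ is large, the lines and conics can be described explicitly by a Wronskian
argument of the kind used by Newman and Slater \cite{NS1979}.

\begin{lemma}\label{lemma4.4}
Let $\Gamma$ be a line or conic on which $c_1z_1^k+\dots+c_sz_s^k=0$, and on which no
coordinate vanishes identically. Suppose that $k\ge s-1$ if $\Gamma$ is a line, and that
$2k>(s-2)(s+1)$ if $\Gamma$ is a conic. Divide the coordinates into groups, putting two
coordinates together when their ratio is constant on $\Gamma$. Then there are at least two
groups, and the sum of $c_iz_i^k$ over each group vanishes on $\Gamma$. If there are
exactly two groups, then every linear equation valid on $\Gamma$ splits in the same way.
\end{lemma}

\begin{proof}
Parametrise $\Gamma$ by binary forms. It is enough to show that the $k$-th powers of at
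most $s$ pairwise non-proportional binary forms of degree $\deg\Gamma$ are linearly
independent. Consider a minimal relation among $q_1^k,\dots,q_\sigma^k$, so that
$3\le\sigma\le s$. After removing any common factor and choosing a suitable affine
parameter, we may suppose that the $q_i$ are polynomials with no common zero, all of the
same degree $e$, where $1\le e\le\deg\Gamma$. The Wronskians of the sets of $\sigma-1$ of
the $q_i^k$ are non-zero and proportional to one another, and have degree at most
$(\sigma-1)(ek-\sigma+2)$. At any given point, omit a polynomial that does not vanish
there. We see in this way that the Wronskian has at least $\sigma e(k-\sigma+2)$ zeros,
counted with multiplicity. Hence $ek\le(\sigma-2)(\sigma e-\sigma+1)$, contrary to
hypothesis.
\end{proof}

We use this lemma together with a consequence of strict convexity. When $k\ge 2$,
\begin{equation}\label{4.1}
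\parbox{0.8\textwidth}{any non-empty collection of at most four positive numbers satisfying
$\sum\pm z_i=\sum\pm z_i^k=0$, with the same signs in both sums, contains two equal numbers
carrying opposite signs.}
\end{equation}

\section{Paucity in four and six variables}
We apply Theorem \ref{theorem1.3} after removing a proper closed subset that contains all
subvarieties of small degree. On that subset we use Salberger's dimension growth theorem
\cite[Theorem 0.1]{Sal2023}: a fixed $j$-dimensional variety of degree at least $2$, defined
over $\dbQ$, has $O(B^{j+\eps})$ rational points of height at most $B$. Any $j$-dimensional
variety has $O(B^{j+1})$ such points. If it is not defined over $\dbQ$ it has $O(B^j)$,
because its rational points lie also on a conjugate. All our exponents are at least $1$, so
the passage from projective points to integral vectors costs at most a logarithm.

\begin{proof}[The proof of Theorem \ref{theorem1.4}]
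For part (a), put $\tet=\max\{\frac23,\frac43(kn)^{-1/3}\}$, and define $a$ and $b$ as in
the proof of Lemma \ref{lemma4.3}. We claim that $\calX$ is not covered by surfaces of
degree $e$ with $\frac32e^{-1/2}>\tet$. Otherwise $e\le 5$, while Lemma \ref{lemma4.2}
gives $e\ge k+n-2\ge 4$. If $b=1$, then $a\in\{5,6\}$, and we have the contradiction
\[
\tfrac32e^{-1/2}\le\tfrac32(a-1)^{-1/2}\le\tfrac43a^{-1/3}.
\]
If $b\ge 2$, then $b\in\{2,3\}$. The curve supplied by Lemma \ref{lemma4.2} has degree at
most $5$ and genus at least $3$, so by Castelnuovo's bound it is a plane curve. Since
$e>b$, its plane lies in a general hyperplane section of the hypersurface
$\sum(x_i^b-y_i^b)=0$. But a non-singular threefold of degree at least $2$ in $\dbP^4$
contains no plane. This proves the claim.

By Lemma \ref{lemma4.3}, these surfaces and all lines and conics on $\calX$ lie in a fixed
proper closed subset. Outside it, Theorem \ref{theorem1.3} applies with
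$\tet_1=\tet_2=\tet_3=\tet$, and yields $O(B^{3\tet+\eps})$ points. Each component of the
closed subset has $O(B^{2+\eps})$ points, unless it is a plane defined over $\dbQ$. Such a
plane contains no positive non-diagonal solution, for otherwise it would contain $\gg B^3$
of them, contrary to \eqref{2.2}. This establishes (a).

For part (b), consider the non-singular fourfold $\sum_{i=1}^3(x_i^n-y_i^n)=0$. By Lemma
\ref{lemma4.2}, there is a proper closed subset containing every subvariety of dimension
$j\ge 1$ and degree less than $n-4+j$. Since
\[
(1+1/j)(4+j)^{-1/j}<3/4\qquad(1\le j\le 4),
\]
Theorem \ref{theorem1.3} gives $O(B^{3+\eps})$ points outside this subset. The fourfold
contains no linear space of dimension $3$, so the subset also has $O(B^{3+\eps})$ points.
\end{proof}

The next estimate is a consequence of \cite{HB1997} and \cite{Sal2023}. We give the short
deduction from Theorem \ref{theorem1.3}.

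\begin{lemma}\label{lemma5.1}
One has $w_m(B)\ll B^{3/2+\eps}$ when $m\ge 3$, and $w_m(B)\ll B^{1+\eps}$ when $m\ge 9$.
\end{lemma}

\begin{proof}
In view of \eqref{2.5}, we may suppose that $m\ge 4$. By Lemma \ref{lemma4.2}, the surface
$x_1^m+x_2^m=y_1^m+y_2^m$ contains only finitely many curves of degree less than $m-1$. Off
these curves we may take $\tet_1=\tet_2=3/(2\sqrt m)$, obtaining $O(B^{3/\sqrt m+\eps})$
points. A line defined over $\dbQ$ contains no positive non-diagonal solution, for
otherwise $w_m(B)\gg B^2$, contrary to \eqref{2.5}. Each of the other curves contributes
$O(B^{1+\eps})$.
\end{proof}

We turn to the inhomogeneous system.

\begin{lemma}\label{lemma5.2}
Suppose that $h\ne 0$, $k\ne n$ and $kn\ge 8$. Then $u_{k,n}(h)\ll B^{5/2+\eps}$. When
$k\ge 16$, one has $u_{k,1}(h)\ll B^{2+\eps}$.
\end{lemma}

\begin{proof}
We apply the affine case of Theorem \ref{theorem1.3} to the points $(1:\bfx:\bfy)$ of
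$\calZ_h$. The varieties $\calZ_h$ are all projectively equivalent over $\overline{\dbQ}$.
By Lemma \ref{lemma4.3}, therefore, the lines on $\calZ_h$ lie in $O(1)$ proper
subvarieties of degree $O(1)$, uniformly in $h$. Every threefold in $\calZ_h$ has degree at
least $8$. On each of these subvarieties we may thus take $\tet_1=\tet_2=1$ and
$\tet_3=1/2$, and we find $O(B^{5/2+\eps})$ points. By Lemma \ref{lemma4.1}, a curve through
any other point has degree at least $2$, and a surface has degree at least $3$. Since
$3^{-1/2}$ and $8^{-1/4}$ are both less than $3/5$, we may take $\tet_1=\dots=\tet_4=3/5$
for these points. There are $O(B^{12/5+\eps})$ of them, and the first assertion follows.

Now let $n=1$ and $k\ge 16$. Suppose that one of our points lies on a line in $\calZ_h$,
and apply Lemma \ref{lemma4.4} with $s=7$. No group is a singleton. If there are at least
three groups, then one not containing $z_0$ has exactly two members, and so $x_i=y_l$ for
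some $i$ and $l$. If there are two groups, then the linear equation splits. The group of
$z_0$ must then have at least two further members, so the other group has at most four, and
\eqref{4.1} again gives $x_i=y_l$. By Lemma \ref{lemma2.1}, the number of points on lines
is at most $9Bv_{k,1}(h)\ll B^{1+\eps}$.

It remains to count the points on no line. By Lemma \ref{lemma4.2}, the surfaces of degree
$3$ in $\calZ_h$ lie in $O(1)$ proper subvarieties of degree $O(1)$. On these we may take
$\tet_1=\tet_2=\tet_3=2/3$. A variety of dimension $j$ through any of the remaining points
has degree at least $2^j$, so for these points we may take $\tet_1=\dots=\tet_4=1/2$. Both
contributions are $O(B^{2+\eps})$.
\end{proof}

\section{Two linear equations when $k\ge 45$}
When $m=n=1$, the bound of Lemma \ref{lemma5.2} gives only $\Xi\ll B^{5+\eps}$. We
therefore work with the variety $\calW\subset\dbP^9$ defined by the whole system
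\eqref{1.1}. Call a solution \emph{relevant} if $x_4^k+x_5^k\ne y_4^k+y_5^k$, so that $\Xi$
is the number of relevant solutions.

\begin{lemma}\label{lemma6.1}
Suppose that $m=n=1$ and $k\ge 45$. Then $O(B^{4+\eps})$ relevant solutions lie on lines or
conics contained in $\calW$.
\end{lemma}

\begin{proof}
By a \emph{pair} we mean two variables $x_i$ and $y_l$ taking the same value. A relevant
solution has no pair within the trailing block. By \eqref{2.7}, the number with a pair
within the leading block is at most $9B\sum_{h\ne 0}v(h)^2\ll B^{4+\eps}$. We discard
these, so that every pair has one member in each block.

Take a remaining solution on a line or conic. Since $2k>88$, Lemma \ref{lemma4.4} applies
with $s=10$. Suppose first that there are two groups, so that both linear equations split.
A group cannot then meet a block in exactly one variable, nor in exactly two, since these
would form a pair. Hence the trailing block lies in one group, and the other group lies in
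the leading block. By relevance it is not the whole of that block, so it has at most four
members. By \eqref{4.1} it contains a pair, a contradiction.

There are thus at least three groups. None has one member, and by Fermat's last theorem
\cite{Wil1995} none has three. Either the groups have sizes $2$, $4$ and $4$, or at least
two of them are pairs. In the first case, Hua's lemma gives $O(B^{2+\eps})$ choices for
each group of four, and the linear equation of the trailing block then determines the pair.
In the second case, deleting two pairs leaves a solution counted by $u(0)$, as one sees on
adding the linear equations. By \eqref{2.3} there are $O(B^3)$ of these, and the linear
equation of the trailing block leaves $O(B)$ choices for the two pairs.
\end{proof}

\begin{lemma}\label{lemma6.2}
Suppose that $m=n=1$ and $k\ge 45$. Then $\Xi\ll B^{4+\eps}$.
\end{lemma}

\begin{proof}
At a singular point of $\calW$, the variables within each block have equal $(k-1)$-st
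powers. The singular locus thus has dimension at most $1$, and $\calW$ is an irreducible
complete intersection of dimension $6$ and degree $k$. Its section by two general
hyperplanes is a non-singular fourfold, so by the Lefschetz theorem every fivefold in
$\calW$ has degree at least $k$.

Let $\calS$ be the set of points arising from relevant solutions that lie on no line or
conic in $\calW$. By Lemma \ref{lemma4.1}, varieties in $\calW$ of dimensions $1,2,3,4,5$
that meet $\calS$ have degrees at least $3,4,4,5,45$ respectively. By Lemma
\ref{lemma4.2} with $\kappa=k-8$, the varieties of dimension $3$ or $4$ and degree less
than $42$ lie in a fixed proper closed subset of $\calW$. Since
$\frac76\cdot 45^{-1/6}<\frac58$, Theorem \ref{theorem1.3} applies to the points of $\calS$
outside this subset with
\[
\tet_1=\tet_2=3/4,\qquad \tet_3=\dots=\tet_6=5/8.
\]
To the points of $\calS$ on any component of the subset, it applies with
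\[
\tet_1=\dots=\tet_4=17/20,\qquad \tet_5=3/5,
\]
because $\frac43\cdot4^{-1/3}$ and $\frac54\cdot5^{-1/4}$ are less than $\frac{17}{20}$,
and $\frac65\cdot45^{-1/5}<\frac35$. In both cases the exponents sum to at most $4$. The
conclusion now follows from Lemma \ref{lemma6.1}.
\end{proof}

\section{A complification argument when $n=1$}
For smaller $k$ we follow \cite{BW2019,BW2021} in applying Cauchy's inequality to $\Xi$,
which leads to a mean value in twelve variables. We gain by removing the diagonal terms
from the fourth moment before differencing.

\begin{lemma}\label{lemma7.1}
One has $\sum_h u_{k,1}(h)^2\ll B^{7+\eps}$ when $k=3$, and
$\sum_h u_{k,1}(h)^2\ll B^{13/2+\eps}$ when $k\ge 4$.
\end{lemma}

\begin{proof}
Write $e(z)=\exp(2\pi iz)$ and $f(\alp,\bet)=\sum_{1\le x\le B}e(\alp x^k+\bet x)$, and put
\[
U(\alp)=\int_0^1|f(\alp,\bet)|^6\d\bet,\qquad V(\alp)=\int_0^1|f(\alp,\bet)|^4\d\bet .
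\]
The Fourier coefficients of $U$ are the numbers $u_{k,1}(h)$. Also $V=v_{k,1}(0)+R$, where
\[
R(\alp)=\sum_{h\ne 0}v_{k,1}(h)e(h\alp).
\]
As a trigonometric polynomial in $\bet$, the function $|f|^2$ has at most $2B$ terms. By
Cauchy's inequality and Parseval's identity, therefore, $|f|^4\le 2BV$, whence
$U^2\le 2BV^3$. Thus $U\ll B^{7/2}$ when $|R|\le B^2$, and $U^2\ll B|R|^3$ otherwise. By
\eqref{2.3}, it follows that
\begin{equation}\label{7.1}
\sum_hu_{k,1}(h)^2=\int_0^1U^2\d\alp\ll B^{13/2}+B\int_0^1|R|^3\d\alp .
\end{equation}
One has $|R|\le R(0)\le B^3$, and $\int_0^1|R|^2\d\alp\ll B^{3+\eps}$ by \eqref{2.7}. This
settles the case $k=3$.

Suppose that $k\ge 4$. The solutions counted by $R$ have the shape
$(x_1,x_2,y_1,y_2)=(z,z+a+b,z+a,z+b)$ with $ab\ne 0$. For these one has
$h=ab\Psi(z;a,b)$, where $\Psi$ is an integral polynomial whose leading term in $z$ is
$k(k-1)z^{k-2}$. Applying Cauchy's inequality to the sum over $a$ and $b$, we obtain
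\[
|R(\alp)|^2\le 4B^2\sum_l\rho(l)e(l\alp),
\]
where $\rho(l)$ counts the solutions of $ab(\Psi(z';a,b)-\Psi(z;a,b))=l$ with $ab\ne 0$ and
with the variables in their natural ranges. Plainly $\rho(0)\ll B^3$. When $l\ne 0$, the
integers $a$, $b$ and $z'-z$ divide $l$, and once they are fixed, $z$ satisfies an equation
of degree $k-3\ge 1$. Hence $\rho(l)\ll B^\eps$. The Fourier coefficients of $|R|^2$ are
non-negative and have sum $R(0)^2$, and so
\[
\int_0^1|R|^4\d\alp\ll B^2\Bigl(B^3\int_0^1|R|^2\d\alp+B^\eps R(0)^2\Bigr)\ll B^{8+\eps}.
\]
Schwarz's inequality now gives $\int_0^1|R|^3\d\alp\ll B^{11/2+\eps}$, and the lemma
follows from \eqref{7.1}.
\end{proof}

On combining this lemma with \eqref{2.7} and Cauchy's inequality, we find that when $n=1$,
\begin{equation}\label{7.2}
\Xi\ll B^{9/2+\eps}\quad(m=2,\ k\ge 3),\qquad \Xi\ll B^{19/4+\eps}\quad(m=1,\ k\ge 4).
\end{equation}

\section{The proofs of Theorems \ref{theorem1.1} and \ref{theorem1.2}}
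We estimate the two terms on the right hand side of \eqref{2.1}. By \eqref{2.2} and Theorem
\ref{theorem1.4}(a), the term $v(0)E_{k,n}(B)$ is always $O(B^{14/3})$. It is $O(B^{9/2})$
unless $\{k,n\}=\{1,4\}$, since $4\cdot 5^{-1/3}<5/2$, and it is $O(B^{4+\eps})$ when
$kn\ge 8$ or $kn=3$. To estimate $\Xi$, we divide the admissible triples into five types.

\begin{enumerate}
\item[(i)] $m\ge 3$. Here $\Xi\le w_m(B)\max_{h\ne 0}u(h)$. By \eqref{2.3} and Lemmata
\ref{lemma5.1} and \ref{lemma5.2}, this is always $O(B^{9/2+\eps})$, and it is
$O(B^{4+\eps})$ when $kn\ge 8$ or $m\ge 9$.

\item[(ii)] $m\le 2$, $k\ge 3$ and $n\ge 2$. Lemma \ref{lemma2.1} and \eqref{2.4} give
$\Xi\ll B^\eps S_n(B)\ll B^{4+2\eps}$.

\item[(iii)] $\{k,m\}=\{1,2\}$, so that $n\ge 3$. Lemma \ref{lemma2.1} gives
$\Xi\ll B^{1+\eps}S_n(B)$. This is $O(B^{9/2+2\eps})$ by \eqref{2.4}, and it is
$O(B^{4+2\eps})$ when $n\ge 8$ by Theorem \ref{theorem1.4}(b).

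\item[(iv)] $(m,n)=(2,1)$, so that $k\ge 3$. By \eqref{7.2} one has $\Xi\ll B^{9/2+\eps}$.
When $k\ge 16$, Lemma \ref{lemma5.2} and \eqref{2.4} give
$\Xi\ll B^{2+\eps}w_2(B)\ll B^{4+2\eps}$.

\item[(v)] $m=n=1$, so that $k\ge 4$. By \eqref{7.2} one has $\Xi\ll B^{19/4+\eps}$. When
$k\ge 45$, Lemma \ref{lemma6.2} gives $\Xi\ll B^{4+\eps}$.
\end{enumerate}

Thus $\Xi\ll B^{9/2+\eps}$ for types (i) to (iv), and $\Xi\ll B^{19/4+\eps}$ for type (v).
Since $T(B)=12B^5+O(B^4)$, this proves Theorem \ref{theorem1.2}. When $kn\ge 8$, we have
obtained $\Xi\ll B^{4+\eps}$ except for the triples $(2,1,n)$ with $n\le 7$, the triples
$(k,2,1)$ with $k\le 15$, and the triples $(k,1,1)$ with $k\le 44$. We have the same bound
when $m\ge 9$. This proves Theorem \ref{theorem1.1}.

\begin{thebibliography}{99}

\bibitem{BP1989} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and
ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

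\bibitem{BHB2004} T. D. Browning and D. R. Heath-Brown, \emph{Equal sums of three powers},
Invent. Math. \textbf{157} (2004), 553--573.

\bibitem{BW2019} J. Br\"udern and T. D. Wooley, \emph{An instance where the major and minor
arc integrals meet}, Bull. London Math. Soc. \textbf{51} (2019); arXiv:1902.05155.

\bibitem{BW2021} J. Br\"udern and T. D. Wooley, \emph{A paucity problem for certain triples
of diagonal equations}, Bull. London Math. Soc. \textbf{54} (2022); arXiv:2106.03986.

\bibitem{HB1997} D. R. Heath-Brown, \emph{The density of rational points on cubic
surfaces}, Acta Arith. \textbf{79} (1997), 17--30.

\bibitem{HB2002} D. R. Heath-Brown, \emph{The density of rational points on curves and
surfaces}, Ann. of Math. (2) \textbf{155} (2002), 553--595.

\bibitem{Hoo1981} C. Hooley, \emph{On another sieve method and the numbers that are a sum
of two $h$th powers}, Proc. London Math. Soc. (3) \textbf{43} (1981), 73--109; II, J. Reine
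Angew. Math. \textbf{475} (1996), 55--75.

\bibitem{LRT2026} C. Lutsko, N. Rome and N. Technau, \emph{Poissonian correlations of
$\alpha n^d$ mod $1$}, arXiv:2605.06974.

\bibitem{Mum1970} D. Mumford, \emph{Varieties defined by quadratic equations}, Questions on
Algebraic Varieties (C.I.M.E., Varenna, 1969), Cremonese, Rome, 1970, 29--100.

\bibitem{NS1979} D. J. Newman and M. Slater, \emph{Waring's problem for the ring of
polynomials}, J. Number Theory \textbf{11} (1979), 477--487.

\bibitem{Sal2005} P. Salberger, \emph{Counting rational points on hypersurfaces of low
dimension}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005), 93--115.

\bibitem{Sal2007} P. Salberger, \emph{Rational points of bounded height on threefolds},
Analytic Number Theory, Clay Math. Proc. \textbf{7}, Amer. Math. Soc., 2007, 207--216.

\bibitem{Sal2023} P. Salberger, \emph{Counting rational points on projective varieties},
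Proc. London Math. Soc. (3) \textbf{126} (2023), 1092--1133.

\bibitem{SW2010} P. Salberger and T. D. Wooley, \emph{Rational points on complete
intersections of higher degree, and mean values of Weyl sums}, J. London Math. Soc. (2)
\textbf{82} (2010), 317--342.

\bibitem{Vau1997} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd edition,
Cambridge University Press, 1997.

\bibitem{VW1995} R. C. Vaughan and T. D. Wooley, \emph{On a certain nonary cubic form and
related equations}, Duke Math. J. \textbf{80} (1995), 669--735.

\bibitem{Ver2025} M. Verzobio, \emph{Counting rational points on smooth hypersurfaces with
high degree}, arXiv:2503.19451.

\bibitem{Wil1995} A. Wiles, \emph{Modular elliptic curves and Fermat's last theorem}, Ann.
of Math. (2) \textbf{141} (1995), 443--551.

\bibitem{Woo1996} T. D. Wooley, \emph{An affine slicing approach to certain paucity
problems}, Analytic Number Theory, Vol. 2, Progr. Math. \textbf{139}, Birkh\"auser, 1996,
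803--815.

\end{thebibliography}
\end{document}
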